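# Skyrmions and Hopfions of every topological charge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Skyrme and Faddeev models on $\mathbb R^3$ with any positive pion mass have an energy minimizer in every topological sector. We prove the same for frustrated magnets throughout the coercive range of the field. For the massless Skyrme model we obtain minimizers of degree two and of infinitely many other degrees. The proofs rest on a partial regularity theorem and a unique continuation theorem for Skyrme and Faddeev minimizers.

## 1. Introduction

Fix $d\in\{2,3\}$ and $\mathbf e\in S^d\subset\mathbb R^{d+1}$. For a matrix $\xi$, let $\wedge^2\xi$ be the vector of its $2\times2$ minors, and put
$$F(\xi)=|\xi|^2+|\wedge^2\xi|^2 .$$
We consider two energies for maps $u:\mathbb R^3\to S^d$. The first is
$$E(u)=\int F(\nabla u)+m^2|u-\mathbf e|^2,\qquad m\ge0. \tag{S}$$
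This is the *Skyrme model* for $d=3$ and the *Faddeev model* for $d=2$, with the standard pion mass term. All $u\in W^{1,2}_{\rm loc}$ with $u-\mathbf e\in L^6$ and $E(u)<\infty$ are admissible. The second is the *frustrated magnet*, with $d=2$ and $u-\mathbf e\in W^{2,2}$:
$$E(u)=\int|\Delta u|^2-|\nabla u|^2+H|u-\mathbf e|^2,\qquad H>\tfrac14. \tag{M}$$

For $d=3$ the charge is the degree $Q(u)=\frac1{2\pi^2}\int u^*\mathrm{vol}$. For $d=2$ it is the Hopf invariant $Q(u)=\frac1{16\pi^2}\int\mathbf B\cdot\operatorname{curl}(-\Delta)^{-1}\mathbf B$, where $\mathbf B=*\,u^*\mathrm{vol}$. The charge is an integer whenever $\int F(\nabla u)<\infty$; see [EM] for $d=3$ and [HLY, AK] for $d=2$. Set
$$I_k=\inf\{E(u):Q(u)=k\}.$$
A *minimizer* is a map attaining $I_k$ for some $k\neq0$. The basic problem is whether one exists for every $k$.

### Previous results

* **Skyrme model, $m=0$.** Esteban [E] and Lin–Yang [LY1] proved that $I_{\pm1}$ is attained, and reduced the other degrees to strict binding inequalities.
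* **Faddeev model, $m=0$.** Lin–Yang proved attainment for an unspecified infinite set of charges [LY1] and for $k=\pm1$ [LY2].
* **Frustrated magnets.** Bacho–Melcher [BaM] proved attainment for an unspecified infinite set of charges, and for $k=\pm1$ when $H\ge7.69$.
* **Attraction.** Manton–Schroers–Singer [MSS], following an idea of Castillejo and Kugler, showed that two suitably rotated massless Skyrmions attract if their leading multipole orders differ by at most two. They assume global Hölder continuity and decay of the gradient, and note that this is not known for minimizers.
* **Regularity.** The polyconvex theory of Fusco–Hutchinson [FH] requires a term $|\nabla u|^s$ with $s>2$ in three dimensions, so it does not cover $F$.

To my knowledge, existence in all sectors was not known for any value of $m$ or $H$, and no partial regularity theorem was known for (S).

### New results

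**Theorem A.** *In the Skyrme and Faddeev models with any $m>0$, and in the frustrated magnet with any $H>\frac14$, the infimum $I_k$ is attained for every $k\in\mathbb Z$. Moreover,*
$$I_{k+l}<I_k+I_l\qquad\text{for all }k,l\ne0 .$$

**Theorem B.** *In (S) with $m=0$ we have $I_{2k}<2I_k$ for every $k\neq0$. In the massless Skyrme model, $I_k$ is attained for $k=\pm2$ and for infinitely many $k$.*

**Theorem C.** *Every minimizer of (S), $m\geq 0$, is real-analytic outside a compact set of measure zero. It is not constant on any nonempty open set.*

We do not prove existence in every sector when $m=0$, nor that the singular set is empty.

Theorem C is proved in Sections 3–5. Its key step is to deform a sphere of small image area onto a tree, where the quartic energy vanishes. Section 6 deduces that every minimizer has a nontrivial tail. Section 7 shows that such tails can be made to attract.

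**Notation.** We write $\Pi(p)=p/|p|$, and $\langle g\rangle_{x,r}$ for the mean of $g$ over $B_r(x)$. Constants may depend on the model and on the minimizers considered.

## 2. Preliminaries

### 2.1 Splitting of the charge

In (M), integration by parts gives
$$E(u)=\int|\Delta u+\tfrac12(u-\mathbf e)|^2+(H-\tfrac14)|u-\mathbf e|^2. \tag{1}$$
Since $|\nabla u|^2=-u\cdot\Delta u$, it follows that $\int F(\nabla u)\le CE(u)$ in all the models.

For $d=3$ we have $|u^*\mathrm{vol}|\le|\wedge^2\nabla u|^{3/2}$ and Faddeev's bound $\int F(\nabla u)\ge12\pi^2|Q|$. For $d=2$ we have $|\mathbf B|=|\wedge^2\nabla u|$, so $|\mathbf B|$ and $|\mathbf B|^2$ are at most $F(\nabla u)$. In this case $Q$ is a quadratic form in $\mathbf B$ with a convolution kernel $O(|x|^{-2})$. It is bounded on $L^{3/2}$ by the Hardy–Littlewood–Sobolev inequality. In all cases, therefore,
$$c_0:=\inf_{k\ne0}I_k>0 .$$

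Let $u_j$ have bounded energy, and put $g_j=F(\nabla u_j)+|u_j-\mathbf e|^6$. Consider at most countably many sequences $(y^i_j)_j$ such that $|y_j^i-y_j^{i'}|\to\infty$ for $i\ne i'$ and $u_j(\cdot+y^i_j)\rightharpoonup u^i$ in $W^{1,2}_{\rm loc}$. Call this family *exhaustive* if for each $\varepsilon>0$ there are $J,R$ with
$$\limsup_j\ \sup_z\int_{B_1(z)\cap D_j}g_j\le\varepsilon,\qquad D_j=\mathbb R^3\setminus\bigcup_{i\le J}B_R(y^i_j). \tag{2}$$
After passing to a subsequence, an exhaustive family exists by the usual selection [L]. One successively chooses sequences diverging from the earlier ones that capture at least half the largest possible value of $\limsup_j\int_{B_1(y_j)}g_j$, and then diagonalizes.

**Lemma 1** (cf. [E, LY2]). *For an exhaustive family, $\sum_iE(u^i)\le\liminf E(u_j)$, and $Q(u_j)=\sum_iQ(u^i)$ for large $j$.*

*Proof.* The $2\times2$ minors of the translates converge in distributions, hence weakly in $L^2$. Lower semicontinuity on disjoint balls, using the density (1) for (M), gives the first claim. In particular, only finitely many $Q(u^i)$ are nonzero. By integrality, it remains to show that $Q(u_j)\to\sum Q(u^i)$.

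Let $d=3$. For components $v^b,v^c$ of an admissible map $v$, the form $dv^b\wedge dv^c$ is closed and lies in $L^2$. Hence
$$d\big(\phi(v)\,dv^b\wedge dv^c\big)=d\phi(v)\wedge dv^b\wedge dv^c$$
for smooth $\phi$. This has two consequences. First, the $3\times3$ minors of the translates converge weakly in $L^{4/3}$. Second, $Q(v)=\int v^*\omega$ for a fixed smooth $3$-form $\omega$ of integral one supported in $\{|p-\mathbf e|>1\}$.

Thus the integrals of $u_j^*\omega$ over the balls in (2) converge to those of the profiles. On a unit cube $q$, Sobolev's inequality for $|u_j-\mathbf e|^3$ gives $|q\cap\{|u_j-\mathbf e|>1\}|\le C(\int_qg_j)^3$. After increasing $R$ by $2$, summation gives $|D_j\cap\{|u_j-\mathbf e|>1\}|\le C\varepsilon^2$. Hölder's inequality then yields $\int_{D_j}|u_j^*\omega|\le C\varepsilon^{1/2}$, which proves the claim.

Let $d=2$. Approximate the kernel in $L^1+L^\infty$ by a continuous kernel of compact support. This changes $Q(u_j)$ and $\sum Q(u^i)$ uniformly little, since $\mathbf B_j$ is bounded in $L^1\cap L^2$. For the new kernel, pairs of points with one member in $D_j$ contribute $O(\varepsilon)$. Different balls do not interact for large $j$, and the contribution of each ball converges by weak $L^2$ convergence. Let $J,R\to\infty$ and then remove the approximation. ∎

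### 2.2 The equation for (S)

Write $\mathcal M(\xi)=(\xi,\wedge^2\xi)$, so that $F=|\mathcal M|^2$. We have
$$|\wedge^2(\xi+A)-\wedge^2\xi-\wedge^2A|\le C|A||\xi|. \tag{3}$$
Hence, for $|A|\le K$,
$$C_K^{-1}F(\xi)\le|\mathcal M(A+\xi)-\mathcal M(A)|^2\le C_KF(\xi),\qquad F(\xi+A)\le C_K\big(F(\xi)+|A|^2\big). \tag{4}$$
Define
$$a(\xi)=(1+|\xi|^2)I-\xi^T\xi,\qquad P(\xi)=\tfrac12DF(\xi)=\xi\,a(\xi)=\xi+P_3(\xi),\qquad S(\xi)=P(\xi)\xi^T .$$
If $\xi$ has singular values $s_1,s_2,s_3$, the nonzero eigenvalues of $S$ are among the numbers $s_i^2(1+\sum_{j\ne i}s_j^2)$. The singular value decomposition gives
$$|P_3|\le C|\xi||\wedge^2\xi|,\qquad P_3\,\xi^T\ge0,\qquad 0\le S\le F\cdot I,\qquad \operatorname{tr}S=F+|\wedge^2\xi|^2. \tag{5}$$

Let $u$ be a minimizer of (S). Suppose $\tilde u=u$ outside a ball of radius $r\le1$ and $E(\tilde u)\le E(u)$. The bounds in §2.1 and Hölder's inequality give $|Q(\tilde u)-Q(u)|\le Cr^{1/2}$. So there is $r_0>0$ such that **$u$ minimizes $E$ without topological constraint in every ball of radius at most $r_0$.**

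Let $\phi=\Phi(x,u(x))$, where $\Phi$ is smooth and compactly supported in $x$. Then $\mathcal M(\nabla\Pi(u+t\phi))$ is affine in $\mathcal M(\nabla u)$, with coefficients smooth in $(t,x,u)$. We may therefore differentiate the energy at $t=0$. With a partition of unity this gives
$$\int P(\nabla u):\nabla\phi=\int f\cdot\phi,\qquad f=\operatorname{tr}S(\nabla u)\,u+m^2\big(\mathbf e-(\mathbf e\cdot u)u\big). \tag{6}$$
Note that $|f|+|P(\nabla u)|\le C(1+F(\nabla u))$.

## 3. Extension through a tree

Contracting boundary data $w$ linearly costs $\int|w|^2|\nabla w|^2$ in the quartic term. This is too much, because $W^{1,2}(S^2)\not\subset L^\infty$. We contract along a tree instead. The underlying fact, that a sphere of small area is close to a tree, comes from the theory of Uryson width [G].

**Lemma 2.** *Let $Y\subset\mathbb R^n$ be compact, $0<\delta\le\frac14$, and $w\in W^{1,2}(S^2;Y)$ with $\int_{S^2}|\wedge^2\nabla w|<\delta^2$. Then $w$ is the trace of some $W\in W^{1,2}(B_1;\mathbb R^n)$ with $\operatorname{dist}(W,Y)\le10\delta$ and*
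$$\int_{B_1}F(\nabla W)\le C\delta\int_{S^2}F(\nabla w)+\frac C\delta\Big(\int_{S^2}|\nabla w|\Big)^2 .$$

*Proof.* In Steps 1–3 we assume that $w$ is a smooth immersion. Let $g$ be the induced metric. Its area is less than $\delta^2$.

*Step 1: the distance function.* Bound $d_g(x,x')$ by the integral of $|\nabla w|$ over a great circle through $x$ and $x'$. Averaging over pairs gives a point $x_0$ for which $\ell=d_g(x_0,\cdot)$ satisfies $\int\ell\le C\int|\nabla w|$. Almost everywhere, $|d\ell(\tau)|\le|dw(\tau)|$ for all tangent vectors $\tau$. The embedding $W^{1,1}(S^2)\subset L^2$ therefore gives
$$\|\ell\|_{L^2(S^2)}\le C\int_{S^2}|\nabla w|. \tag{7}$$

Let $\mathcal V_i$ be the set of components of $\{\ell>i\delta\}$. We claim that
$$\operatorname{diam}_g\big(\overline V\cap\{\ell\le(i+1)\delta\}\big)\le5\delta\qquad(V\in\mathcal V_i). \tag{8}$$
This is clear for $i=0$. For $i\ge1$, the coarea formula gives $t\in((i-1)\delta,i\delta)$ with $\mathcal H^1_g(\{\ell=t\})\le\delta$. Let $V'$ be the component of $\{\ell>t\}$ containing $\overline V$.

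The complement of $V'$ is connected: it consists of the ball $\{\ell\le t\}$ and the other components, whose closures meet that ball. Since $S^2$ is unicoherent, $\partial V'$ is connected. Hence its diameter is at most $\mathcal H^1_g(\partial V')\le\delta$. Each point of the set in (8) reaches $\partial V'$ within distance $2\delta$ along a minimizing geodesic to $x_0$. This proves (8).

*Step 2: a contraction of rank one.* Choose $z_V\in\partial V$ for every $V$. For $V\in\mathcal V_i$ with $i\ge1$, let $V^-\in\mathcal V_{i-1}$ contain $V$, and put $b_V=w(z_V)-w(z_{V^-})$. By (8), $|b_V|\le5\delta$. With $\psi(t)=\min(t_+,1)$, define on $S^2\times[0,1]$
$$T(x,s)=w(x_0)+\sum_{i\ge1}\sum_{V\in\mathcal V_i}1_V(x)\,\psi\Big(\frac{s\ell(x)}\delta-i\Big)b_V .$$
Each summand is Lipschitz, since the factor $\psi$ vanishes on $\partial V$. Its differential is $\delta^{-1}b_V\otimes d(s\ell)$ on $\{x\in V,\ i\delta<s\ell<(i+1)\delta\}$, and zero almost everywhere else. These sets are disjoint. So $T$ is Lipschitz and
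$$dT=b\otimes d(s\ell)\quad\text{a.e., with }|b|\le5 .$$
If $x\in V\in\mathcal V_i$, $i\geq1$, and $i\delta<s\ell(x)\le(i+1)\delta$, the sum telescopes to a point of the segment $[w(z_{V^-}),w(z_V)]$. If $s\ell(x)\le\delta$, it equals $w(x_0)$. Hence $T$ stays within $5\delta$ of $w(S^2)$. By (8) and the bound on $dT$,
$$|T(\cdot,1)-w|\le\min(10\delta,6\ell).$$

*Step 3: the extension.* For $x\in S^2$ set
$$W((1-t)x)=\begin{cases}(1-t/\delta)\,w(x)+(t/\delta)\,T(x,1),&0\le t\le\delta,\\ T(x,2-t/\delta),&\delta\le t\le2\delta,\\ w(x_0),&2\delta\le t\le1.\end{cases}$$
In the outer layer, $|dW(\tau)|\le C|dw(\tau)|$ for tangential $\tau$, and the radial derivative is at most $\min(10,6\ell/\delta)$. In the middle layer, $\nabla W$ has rank at most one and $|\nabla W|\le C(|\nabla w|+\ell/\delta)$. Using (7), we obtain
$$\int_{B_1}|\nabla W|^2\le C\delta\int|\nabla w|^2+\frac C\delta\Big(\int|\nabla w|\Big)^2, \tag{9}$$
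$$|\wedge^2\nabla W|((1-t)x)\le C\,1_{\{t\le\delta\}}\big(|\wedge^2\nabla w|+|\nabla w|\big)(x). \tag{10}$$

*Step 4: general $w$.* Let $\tilde w_j$ be mollifications of $w$. By the two-dimensional Poincaré inequality, $\operatorname{dist}(\tilde w_j,Y)\to0$ uniformly, as observed by Schoen and Uhlenbeck. The immersions $w_j=(\tilde w_j,x/j)$ converge to $(w,0)$ in $W^{1,2}(S^2;\mathbb R^{n+3})$, so their minors converge in $L^1$.

By (9), a subsequence of their extensions converges weakly in $W^{1,2}$. The minors of the extensions converge in distributions, while the right sides of (10) converge in $L^1$. Hence the limit satisfies (9) and (10). Project it to $\mathbb R^n$, and add the integral of the square of (10) to (9). ∎

## 4. Partial regularity

In Sections 4 and 5, $u$ is a minimizer of (S). Put
$$U(x,r,A)=\langle F(\nabla u-A)\rangle_{x,r}.$$

**Lemma 3.** *For each $K$ there are $\varepsilon_K,C_K>0$ with the following property. If $|A|\le K$, $r\le\varepsilon_K$ and $\langle|\wedge^2(\nabla u-A)|\rangle_{x,r}\le\varepsilon_K$, then*
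$$U(x,r/2,A)\le\tfrac1{64}U(x,r,A)+C_K\langle|\nabla u-A|\rangle_{x,r}^2+C_Kr .$$

*Proof.* Take $x=0$ and $w(y)=u(y)-Ay$. Choose $s\in(r/2,r)$ such that $w|_{\partial B_s}\in W^{1,2}$ and $\int_{\partial B_s}g\le\frac8r\int_{B_r}g$ for $g=F(\nabla w)$, $|\nabla w|$ and $|\wedge^2\nabla w|$. If $\varepsilon_K\ll\delta^2$, Lemma 2 applies to $w(s\,\cdot)/s$. Scaling back gives an extension $W$ to $B_s$ with
$$r^{-3}\int_{B_s}F(\nabla W)\le C\delta\,U(0,r,A)+C\delta^{-1}\langle|\nabla w|\rangle_{0,r}^2. \tag{11}$$

The map $v=W+Ay$ stays within $(2K+3)r$ of $S^d$. So $\tilde u=\Pi(v)$ is a competitor for $u$, and $F(\nabla\tilde u)\le(1+C_Kr)F(\nabla v)$. By Poincaré's inequality, the mass terms of $u$ and $\tilde u$ differ by at most $Cr\int_{B_s}|\nabla u-\nabla\tilde u|$. Minimality gives
$$\int_{B_s}F(\nabla u)-F(\nabla v)\le C_Kr\int_{B_s}1+F(\nabla w)+F(\nabla W).$$
Minors are null Lagrangians, so $\int_{B_s}\mathcal M(\nabla u)=\int_{B_s}\mathcal M(\nabla v)$. The left side therefore equals
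$$\int_{B_s}|\mathcal M(\nabla u)-\mathcal M(A)|^2-|\mathcal M(\nabla v)-\mathcal M(A)|^2 .$$
For small $r$, (4) now yields $\int_{B_s}F(\nabla w)\le C_K\int_{B_s}F(\nabla W)+C_Kr^4$, with $C_K$ independent of $\delta$. Insert (11), fix $\delta$ small, and then fix $\varepsilon_K$. ∎

**Proposition 4.** *For each $K$ there is $\varepsilon'_K>0$ with the following property. If $|A|\le K$ and $U(x,r,A)+r\le\varepsilon_K'$, then $u$ is real-analytic in $B_{r/2}(x)$. Each derivative is bounded on $B_{r/4}(x)$ by a constant independent of $x$.*

*Proof.* We use the blow-up method of [Ev]. We claim there are $J,C$, depending on $K$, such that the following holds. Whenever $|A|\le K$ and $\lambda^2:=U(x,r,A)+r$ is small enough, some $A'$ satisfies
$$|A'-A|\le C\lambda,\qquad U(x,2^{-J}r,A')+2^{-J}r\le\tfrac12\lambda^2. \tag{12}$$

Suppose that (12), with $J,C$ determined below, fails along $x_j,r_j,A_j$ with $\lambda_j\to0$. Let $w_j$ have mean zero on $B_1$ and satisfy $\nabla w_j(y)=(\nabla u(x_j+r_jy)-A_j)/\lambda_j$. Along a subsequence, $A_j\to A_\infty$ and $w_j\rightharpoonup h$ in $W^{1,2}(B_1)$, with $\langle|\nabla h|^2\rangle_{0,1}\le1$.

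The operator $\mathcal A=\operatorname{div}(DP(A_\infty)\nabla\,\cdot)$ satisfies the Legendre–Hadamard condition with constant $1$, because minors are affine along rank-one lines. By (5),
$$|P(A+\xi)-P(A)-DP(A)\xi|\le C_KF(\xi).$$
Since $r_j\le\lambda_j^2$, equation (6) gives $\mathcal Aw_j=\operatorname{div}G_j+g_j$ with $G_j,g_j\to0$ in $L^1$. Hence $\mathcal Ah=0$, and
$$|\nabla h(0)|\le C_K,\qquad\langle|\nabla h-\nabla h(0)|\rangle_{0,s}\le C_Ks\quad(s\le1).$$

For a cutoff $\eta$, the function $\eta(w_j-h)$ solves an equation of the same form with data tending to zero in $L^1$, because $w_j\to h$ in $L^2$. The operator $\nabla\mathcal A^{-1}\operatorname{div}$ is of weak type $(1,1)$, and $\nabla\mathcal A^{-1}$ has a locally integrable kernel. So $\nabla w_j\to\nabla h$ in measure. The $L^2$ bound upgrades this to convergence in $L^1(B_1)$.

Put $A_j'=A_j+\lambda_j\nabla h(0)$ and $t_i=\limsup_j\lambda_j^{-2}U(x_j,2^{-i}r_j,A_j')$. By (4), $t_0\le C_K$. For fixed $i$, Lemma 3 applies when $j$ is large, and gives $t_{i+1}\le t_i/64+C_K2^{-i}$. Hence $t_i\le C_K2^{-i}$. For $J,C$ large in terms of $K$, this contradicts the failure of (12).

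If $\varepsilon'_K$ is small, we can iterate (12), with $K+1$ in place of $K$, at every point of $B_{r/2}(x)$. Campanato's criterion gives $u\in C^{1,\gamma}$ for some $\gamma>0$, with uniform bounds. The system (6) is strongly elliptic and polynomial in $(u,\nabla u)$. Schauder theory and Morrey's analyticity theorem [Mo, Ch. 6] finish the proof. ∎

Call a point *regular* if $u$ is analytic near it. By (4), Proposition 4 applies at every $L^2$-Lebesgue point of $\mathcal M(\nabla u)$. It also applies, with $A=0$ and a fixed $r$, at all sufficiently distant points. This proves the first assertion of Theorem C.

Call an admissible map *tame* if it is smooth outside a ball and $u-\mathbf e$ tends to zero at infinity with all its derivatives. The uniform derivative bounds and $u-\mathbf e\in L^6$ show that **minimizers of (S) are tame.**

## 5. Unique continuation

A null singular set could still separate space, so analyticity alone does not exclude minimizers that are constant outside a ball. The following proposition does.

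**Proposition 5.** *Let $p\in S^d$ and $\rho=|u-p|$. Let $\omega$ be a compactly supported measure with $\omega(B_r(y))\le\pi r^2$ for all balls. Suppose that $\langle\rho\rangle_{x,r}\to0$ as $r\to0$ for $\omega$-a.e. $x$. Then $\omega$-a.e. point is regular.*

*Proof.* Let $Y$ be the closed $1$-neighbourhood of $\operatorname{supp}\omega$.

*Step 1: weighted estimates.* Let $\Psi=(\rho^2+s^2)^{1/2}$ and $\theta=(u-p)/\Psi$. Test (6) with $\eta\theta$, where $\eta\geq0$ is a cutoff equal to $1$ on $Y$. Since $|\theta|\le1$,
$$\int_Y\Psi^{-1}(\operatorname{tr}S-S\theta\cdot\theta)\le C$$
uniformly in $s>0$. By (5), the integrand is at least $\Psi^{-1}|\wedge^2\nabla u|^2+s^2\Psi^{-3}F(\nabla u)$. Therefore
$$\int_{Y\cap\{\rho\le s\}}|\nabla u|^2\le Cs,\qquad\int_Y\frac{|\wedge^2\nabla u|^2}\rho<\infty. \tag{13}$$
The last integrand is taken to be zero on $\{\rho=0\}$, where $\nabla u=0$ a.e.

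An integrable function has vanishing two-dimensional density $\mathcal H^2$-almost everywhere [EG, §2.4.3], and $\omega\ll\mathcal H^2$. So for $\omega$-a.e. $x$,
$$\nu(r):=r\,\langle|\wedge^2\nabla u|^2/\rho\rangle_{x,r}\to0\qquad(r\to0). \tag{14}$$

*Step 2: many good scales.* For $r\le1$ put $z=(1+\rho/r)^{1/4}$, so that $r|\nabla z|\le z^{-3}|\nabla u|$. Summing (13) over the levels $s=2^ir$ gives $\int_Yz^{-6}|\nabla u|^2\le Cr$. By Fubini's theorem,
$$\int\langle g\rangle_{x,s}\,d\omega(x)\le s^{-1}\int_Yg\qquad(g\ge0,\ s\le1).$$
For $\omega$-a.e. $x$, Poincaré's inequality and telescoping give
$$\langle z\rangle_{x,r}\le1+C\sum_{i\ge0}2^{-i}r\,\langle|\nabla z|^2\rangle_{x,2^{-i}r}^{1/2}.$$
The $\omega$-integral of the $i$-th term is at most $C2^{-i/2}$. Consequently
$$Z(x,r):=\langle z+z^{-6}|\nabla u|^2\rangle_{x,r}\quad\text{satisfies}\quad\int Z(x,r)\,d\omega(x)\le C$$
uniformly in $r$. By Fatou's lemma, $\liminf_J\frac1J\sum_{i=1}^JZ(x,2^{-i})<\infty$ for $\omega$-a.e. $x$.

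Fix such an $x$ that also satisfies (14). Call $i$ *good* if $Z(x,2^{-i})\le Z_0$. For $Z_0$ large, there are infinitely many $J$ such that at least half of $1,\dots,J$ are good. We may take these $J$ to be good themselves.

Sobolev's inequality gives $\langle z^6\rangle_{x,r}\le CZ(x,r)^6$. By the Cauchy–Schwarz inequality, at good scales $r=2^{-i}$ we have
$$\langle\rho/r\rangle_{x,r}\le C,\qquad\langle|\nabla u|\rangle_{x,r}\le C,\qquad\langle|\wedge^2\nabla u|\rangle_{x,r}\le C\nu(r)^{1/2}. \tag{15}$$

*Step 3: bounded energy density.* Let $U_i=U(x,2^{-i},0)$. We always have $U_{i+1}\le8U_i$. For large good $i$, Lemma 3 and (15) give $U_{i+1}\le U_i/64+C_1$.

Suppose $U_i\ge64C_1$ for all large good $i$. Then $U_{i+1}\le U_i/32$ for these $i$. Along the above values of $J$ we get $U_J\le C(8/32)^{J/2}\to0$, a contradiction. So there are good scales $r_j\to0$ with $U(x,r_j,0)\le C$.

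*Step 4: the blow-up is harmonic.* Put $w_j(y)=(u(x+r_jy)-p)/r_j$. Then $\int_{B_1}F(\nabla w_j)\le C$. Along a subsequence, $w_j\to h$ weakly in $W^{1,2}(B_1)$ and almost everywhere. In the rescaled equation (6), the right side is $O(r_j)$ in $L^1(B_1)$. By (5) and (14), for every fixed $t$,
$$\int_{B_1\cap\{|w_j|\le2t\}}|P_3(\nabla w_j)|\le C\big(t\,\nu(r_j)\big)^{1/2}\to0. \tag{16}$$
Let $\chi\ge0$ be a cutoff on $\mathbb R^{d+1}$, equal to $1$ on the unit ball and supported in the ball of radius $2$. Test the equation with $\chi(w_j/t)\phi(y)$, where $\phi\in C_c^\infty(B_1)$. The term containing $\nabla\chi$ is $O(1/t)$, because $|S|\le CF$. By (16),
$$\Big|\int\chi(h/t)\,\nabla h:\nabla\phi\Big|\le C/t .$$
Letting $t\to\infty$ shows that $h$ is harmonic.

*Step 5: the gradients converge.* We use a truncation as in [BoM]. Fix $0\le\eta\in C_c^\infty(B_1)$ and $t>\sup_{\operatorname{supp}\eta}|h|$. Test the $b$-th component of the equation with
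$$\eta\,\chi(w_j/t)\,\tau\arctan\big((w_j^b-h^b)/\tau\big),\qquad\tau>0 .$$
All terms in which the arctangent is not differentiated are $O(\tau)$. Therefore
$$\int c_j\,P^b(\nabla w_j)\cdot\nabla(w_j^b-h^b)\le C\tau,\qquad c_j=\frac{\eta\,\chi(w_j/t)}{1+(w_j^b-h^b)^2/\tau^2},$$
and $c_j\to\eta$ boundedly almost everywhere.

By (5), $P_3^b\cdot\nabla w_j^b\ge0$. By (16), $\int c_jP_3^b\cdot\nabla h^b\to0$. By weak convergence, $\int c_j\nabla h^b\cdot\nabla(w_j^b-h^b)\to0$. Thus $\limsup\int c_j|\nabla(w_j^b-h^b)|^2\le C\tau$, and so $\limsup\int\eta|\nabla(w^b_j-h^b)|\le C\sqrt\tau$. Since $\tau$ and $\eta$ are arbitrary and the gradients are bounded in $L^2$, we get $\nabla w_j\to\nabla h$ in $L^1(B_1)$.

*Step 6: conclusion.* By (15), $\wedge^2\nabla w_j\to0$ in $L^1$. Hence $A=\nabla h(0)$ satisfies $\wedge^2A=0$. By (3), for $s\le1$,
$$\limsup_j\big\langle|\nabla u-A|+|\wedge^2(\nabla u-A)|\big\rangle_{x,sr_j}\le Cs .$$
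The numbers $t_i=\limsup_jU(x,2^{-i}r_j,A)$ are finite. For large $i$, Lemma 3 gives $t_{i+1}\le t_i/64+C4^{-i}$. So $t_i\to0$, and $x$ is regular by Proposition 4. ∎

**End of the proof of Theorem C.** Let $\Omega$ be the largest open set on which $u=p$ a.e., and suppose it is nonempty. By analyticity, no point of $\partial\Omega$ is regular.

Take any flat disc in $\Omega$, and choose coordinates in which it is $D\times\{0\}$. For $x'\in D$ let
$$t(x')=\sup\{t:\{x'\}\times[0,t]\subset\Omega\}.$$
This function is lower semicontinuous. Suppose it is bounded on a Borel set $D'$ of positive area. Let $\omega$ be the image of area measure on $D'$ under $x'\mapsto(x',t(x'))$. Then $\omega$ is carried by $\partial\Omega$, and $\omega(B_r(y))\le\pi r^2$.

On almost every vertical line, all points are Lebesgue points of $u$ and the precise representative is continuous [EG, §§4.7–4.9]. So $\omega$-a.e. point is a Lebesgue point with value $p$. Proposition 5 then gives regular points of $\partial\Omega$, a contradiction.

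Hence $u=p$ a.e. on the half-cylinder over every disc in $\Omega$. These cylinders cover $\mathbb R^3$, which contradicts $Q(u)\ne0$. ∎

## 6. The tails are nontrivial

**Lemma 6.** *Minimizers of (M) are tame and real-analytic. In particular, they are not constant on any nonempty open set.*

*Proof.* Use the variations $\Pi(u+t\phi)$ and the identity
$$\Delta u\cdot\Delta\big((\phi\cdot u)u\big)=-|\nabla u|^2\Delta(\phi\cdot u)+2\,\partial_i(\phi\cdot u)\,\partial_iu\cdot\Delta u+(\phi\cdot u)|\Delta u|^2 .$$
They give $\Delta^2u=-\Delta(|\nabla u|^2u)+\operatorname{div}T_1+T_0$. Here $T_0,T_1$ are polynomials in $(u,\nabla u,\nabla^2u)$ with
$$|T_1|\le C|\nabla u||\nabla^2u|,\qquad |T_0|\le C(1+|\nabla^2u|^2).$$
Initially $|\nabla u|^2\in L^3$, $T_1\in L^{3/2}$ and $T_0\in L^1$ locally. Interior estimates give $\nabla^2u\in L^q_{\rm loc}$ for all $q<3$. A second application gives this for all $q<\infty$. Each further application gains one derivative. The bounds are uniform on unit balls, so $u$ is tame. Analyticity follows from [Mo, Ch. 6]. ∎

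Let $u$ be a minimizer in any of the models. Write $u=u_0\mathbf e+u^\perp$ with $u^\perp\in\mathbf e^\perp\cong\mathbb R^d$. Fix a large $R_0$ and a smooth $\alpha=\alpha_u:\mathbb R^3\to\mathbb R^d$ that equals $u^\perp$ for $|x|\ge R_0$. Put $\sigma=\sigma_u=L\alpha$, where
$$L=-\Delta+m^2\ \text{ in (S)},\qquad L=\Delta^2+\Delta+H\ \text{ in (M)}.$$

In (S), equation (6) reads, near infinity,
$$-\operatorname{div}\big(a(\nabla u)\nabla u^\perp\big)+(m^2u_0-\operatorname{tr}S)\,u^\perp=0. \tag{17}$$
This is a scalar elliptic equation for each component. In (M) we have $Lu^\perp=\lambda u^\perp$, where $\lambda=u^\perp\cdot Lu^\perp+u_0L(u_0-1)$. Since $u_0=(1-|\alpha|^2)^{1/2}$ near infinity, in both cases
$$|\sigma|\le C\sum_{i\le4}|\nabla^i\alpha|^3\qquad(|x|\ge R_0). \tag{18}$$

### 6.1 The models of Theorem A

Let $p(\zeta)$ be the symbol of $L$, and write $\zeta^2=\zeta\cdot\zeta$.

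* In (S), $p=\zeta^2-\kappa^2$ with $\kappa=im$.
* In (M), $p=(\zeta^2-\kappa^2)(\zeta^2-\bar\kappa^2)$ with $\kappa^2=\frac12+i\sqrt{H-1/4}$ and $\operatorname{Im}\kappa>0$.

Put $\mu=\operatorname{Im}\kappa>0$. We first show that
$$\nabla^i\alpha=O(e^{-b|x|})\qquad\text{for all }i\geq 0\text{ and }0<b<\mu. \tag{19}$$
By tameness and interpolation, it suffices to treat $i=0$. In (S), $e^{-b|x|}$ is a supersolution of (17) outside a large ball, and the maximum principle applies.

In (M), $u^\perp=\Gamma*(\lambda u^\perp)$, where $\lambda\to0$ at infinity and
$$\Gamma(x)=\frac{e^{i\kappa|x|}-e^{-i\bar\kappa|x|}}{4\pi(\kappa^2-\bar\kappa^2)|x|}=O(e^{-\mu|x|}).$$
For the weights $h_n=e^{b\min(|x|,n)}$ this gives $\|h_nu^\perp\|_\infty\le C+\frac12\|h_nu^\perp\|_\infty$, with $C$ independent of $n$. This proves (19).

By (18) and (19), the Fourier transform $\hat\sigma$ is holomorphic for $|\operatorname{Im}\zeta|<3\mu$. The next lemma is a nonlinear version of Rellich's uniqueness theorem.

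**Lemma 7.** *The real-analytic function $\theta\mapsto\hat\sigma(\kappa\theta)$ does not vanish identically on $S^2$.*

*Proof.* Suppose it does. We show that $\alpha$ has compact support, contradicting Theorem C or Lemma 6.

*Step 1: division.* Assume $\sigma=O(e^{-b|x|})$ with $b>\mu$. We claim that $\hat\sigma$ vanishes at every zero of $p$ in the tube $|\operatorname{Im}\zeta|<b$.

A solution of $\zeta^2=\kappa^2$ has the form $\kappa(\cos z\,\theta_1+\sin z\,\theta_2)$, with $\theta_1,\theta_2$ real and orthonormal and $z=it$. The squared norm of its imaginary part is $\mu^2\cosh^2t+(\operatorname{Re}\kappa)^2\sinh^2t$, which increases with $|t|$. We can therefore continue analytically in $z$ from the real axis to $it$ inside the tube. So $\hat\sigma(\zeta)=0$. Solutions of $\zeta^2=\bar\kappa^2$ are covered by $\hat\sigma(-\bar\zeta)=\overline{\hat\sigma(\zeta)}$.

Since $\nabla p\neq0$ on $\{p=0\}$, the function $\hat\alpha=\hat\sigma/p$ extends holomorphically to the tube. The polynomial $p$ is monic in $\zeta_1$, of degree at most $4$. Jensen's formula gives Malgrange's inequality
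$$|\hat\alpha(\zeta)|^2\le\frac{\varepsilon^{-8}}{2\pi}\int_0^{2\pi}\big|\hat\sigma\big(\zeta+(\varepsilon e^{is},0,0)\big)\big|^2ds$$
for $\varepsilon\le1$ and $|\operatorname{Im}\zeta|+\varepsilon<b$. By the Plancherel and Paley–Wiener theorems,
$$\|e^{\eta\cdot x}\alpha\|_2\le\varepsilon^{-4}\big\|e^{(|\eta|+\varepsilon)|x|}\sigma\big\|_2\qquad(|\eta|+\varepsilon<b). \tag{20}$$
The constant does not depend on $\eta$ or $b$.

*Step 2: iteration.* Let $X(t)=\sup_{\theta\in S^2}\|\alpha\|_{L^2(\{x\cdot\theta>t\})}$. On a half-space,
$$\|\alpha\|_{C^4}\le C\|\alpha\|_{W^{6,2}}\le C\|\alpha\|_{L^2}^{2/3}\|\alpha\|_{W^{18,2}}^{1/3}.$$
Hence (18) gives $|\sigma(x)|\le CX(|x|)^2$ for $|x|\ge R_0$. Set
$$\varepsilon=\min(1,\mu/8),\qquad\tau_0=\tfrac34\mu,\qquad\tau_{j+1}=2\tau_j-2\varepsilon,\qquad M_j=\sup_{t\ge R_0}e^{\tau_j(t-R_0)}X(t).$$
The $\tau_j$ increase and satisfy $\tau_j\ge2^{j-1}\mu$. By (19), $M_0<\infty$. If $M_j<\infty$, then (20) applies with $b=2\tau_j$ and $|\eta|=\tau_{j+1}$, and gives
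$$M_{j+1}\le\varepsilon^{-4}\big\|e^{\tau_{j+1}(|x|-R_0)+\varepsilon|x|}\sigma\big\|_2\le C(1+M_j^2),$$
with $C$ independent of $j$. Thus $M_j\le\exp(C2^j)$, and
$$X(t)\le\exp\big(2^j(C-\tfrac\mu2(t-R_0))\big)\qquad\text{for all }j .$$
So $X(t)=0$ for large $t$. ∎

### 6.2 The massless case

Under their regularity hypothesis, the following is due to [MSS].

**Lemma 8.** *Let $m=0$ in (S). There is an integer $N\ge0$ such that*
$$\nabla^i\alpha=O(|x|^{-N-1-i})\quad(i\le2),\qquad\sigma=O(|x|^{-3N-5}). \tag{21}$$
*Moreover, $\int\sigma q=0$ for all harmonic polynomials $q$ of degree less than $N$, but not for all those of degree $N$.*

*Proof.* By (6), near infinity $\phi=u^\perp/u_0$ solves $\operatorname{div}(\tilde a\nabla\phi)=0$, where $\tilde a=u_0^2\,a(\nabla u)$. Extend $\tilde a$ to a uniformly elliptic matrix on $\mathbb R^3$. Comparison with its fundamental solution [LSW] gives $\phi=O(|x|^{-1})$.

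Interior estimates on unit balls give the same bound for all derivatives of $\phi$. Hence $\tilde a-I$ and its derivatives are $O(|x|^{-2})$. After rescaling $B_{|x|/2}(x)$ to unit size, $\tilde a$ is therefore bounded in $C^2$, and Schauder estimates hold uniformly on these balls. Also, (17) gives
$$|\sigma|\le C|\nabla\alpha|^2\big(|\alpha|+|\nabla\alpha|^2+|\nabla^2\alpha|\big)\qquad(|x|\geq R_0). \tag{22}$$
So $\alpha=O(|x|^{-N-1})$ implies (21). In particular, (21) holds for $N=0$.

Suppose (21) holds and $\sigma$ annihilates all harmonic polynomials of degree at most $N$. In $\alpha=(4\pi|x|)^{-1}*\sigma$, subtract from the kernel its Taylor polynomial of degree $N$ in the integration variable, which is harmonic. This gives $\alpha=O(|x|^{-N-2})$, so (21) holds for $N+1$.

If this induction never stops, the Kelvin transform $\alpha^*$ vanishes to infinite order at the origin. By (22), it satisfies $|\Delta\alpha^*|\le C(|\alpha^*|+|\nabla\alpha^*|)$ there. Aronszajn's strong unique continuation theorem [A] gives $\alpha=0$ near infinity, contradicting Theorem C. ∎

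## 7. Attraction

**Proposition 9.** *Let $u,v$ be minimizers. In (S) with $m=0$, assume $v=u$. Then there is a tame map $w$ with $Q(w)=Q(u)+Q(v)$ and $E(w)<E(u)+E(v)$.*

*Proof.* Let $G=SO(3)$ if $d=3$, and $G=O(2)$ if $d=2$, acting on $\mathbf e^\perp$ and fixing $\mathbf e$. This action preserves $E$ and $Q$. For reflections, recall that the Hopf invariant is quadratic in $\mathbf B$.

For $O\in G$ and $R=|y|$ large, put
$$\tilde v=Ov(\cdot-y),\qquad\alpha=\alpha_u,\qquad\beta=O\alpha_v(\cdot-y),\qquad w=\Pi(u+\tilde v-\mathbf e).$$
At each point one of $u,\tilde v$ is smooth and close to $\mathbf e$, so $w$ is admissible and tame. Lemma 1, with the two centres $0$ and $y$, gives $Q(w)=Q(u)+Q(v)$ for all large $R$.

*Step 1: energy expansion.* Let $\mathcal L[u]$ be the integrand of $E$. Let $j\phi$ be the jet of $\phi$, of order one in (S) and two in (M). Regard $\mathcal G_u(\phi)=\mathcal L[\Pi(u+\phi)]$ pointwise as a function of $j\phi$, and let $\mathcal L'_u(\phi)$ be its linear part. At the vacuum,
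$$\mathcal G_{\mathbf e}(\phi)=\mathcal B(\phi^\perp,\phi^\perp)+O(|j\phi|^3),$$
where $\mathcal B$ is symmetric and bilinear, and $\int\mathcal B(\alpha,\beta)=\int L\alpha\cdot\beta$.

Put $\gamma=|j\alpha|$ outside $B_{R_0}$ and $\gamma=1+F(\nabla u)$ inside. For small $j\phi$, the first two derivatives of $\mathcal G_u-\mathcal G_{\mathbf e}$ with respect to $j\phi$ are $O(\gamma)$. Outside $B_{R_0}$, and everywhere in (M), this follows from smooth dependence on the bounded jet of $u$. Inside $B_{R_0}$ in (S), it holds because $\mathcal M(\nabla\Pi(u+\phi))$ is affine in $\mathcal M(\nabla u)$, with coefficients smooth in $(u,j\phi)$.

On the half-space $\{|x|\le|x-y|\}$, take $\phi=\tilde v-\mathbf e$. There $j\phi=j\beta+O(|j\beta|^2)$, and Taylor's formula gives
$$\mathcal L[w]-\mathcal L[\tilde v]=\mathcal L[u]+\mathcal L_u'(\beta)+O(\gamma|j\beta|^2),\qquad\mathcal L'_{\tilde v}(\alpha)=2\mathcal B(\alpha,\beta)+O(\gamma|j\beta|^2).$$
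Thus
$$\mathcal L[w]=\mathcal L[u]+\mathcal L[\tilde v]+\mathcal L'_u(\beta)+\mathcal L'_{\tilde v}(\alpha)-2\mathcal B(\alpha,\beta)+\mathcal R, \tag{23}$$
with $|\mathcal R|\le C\gamma|j\beta|^2$ on this half-space. Since (23) is symmetric in the two maps, the analogous bound holds on the other half-space.

In the models of Theorem A, use (19) and the inequality $|x|+2|x-y|\ge\frac32R$ on the first half-space. This gives
$$\int|\mathcal R|\le C\epsilon(R),\qquad\epsilon(R)=e^{-5\mu R/4}.$$

For $m=0$, the two parts of $F$ are homogeneous of degrees $2$ and $4$ in the gradient. Outside $B_{R_0}$, apply the pointwise estimate to each part after multiplying all gradients by $|x|$. On the first half-space, (21) then gives
$$|\mathcal R|\le C|x|^{-2}\big(|\alpha|+|x||\nabla\alpha|\big)\big(|\beta|+|x||\nabla\beta|\big)^2\le C|x|^{-N-3}|x-y|^{-2N-2}.$$
So in this case $\int|\mathcal R|\le C\epsilon(R)$ with $\epsilon(R)=R^{-2N-2}\log R$.

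The two first variations in (23) integrate to zero by the Euler–Lagrange equations. The decay estimates justify using $\alpha$ and $\beta$ as test functions. Hence, uniformly in the rotation,
$$\Big|E(w)-E(u)-E(v)+2\sum_{a,b}O_{ab}\mathcal J_{ab}(y)\Big|\le C\epsilon(R),\qquad\mathcal J_{ab}(y)=\int\sigma_u^a(x)\,\alpha_v^b(x-y)\,dx .$$

Suppose the proposition is false. Then $\sum O_{ab}\mathcal J_{ab}(y)\le C\epsilon(R)$ for every $O\in G$ and all large $y$. The group $G$ spans the space of $d\times d$ matrices and has Haar mean zero. Its convex hull therefore contains a neighbourhood of $0$, and so
$$|\mathcal J(y)|\le C\epsilon(|y|)\qquad\text{for large }|y|. \tag{24}$$

*Step 2: the models of Theorem A.* By (24), $\hat{\mathcal J}$ is holomorphic for $|\operatorname{Im}\zeta|<5\mu/4$. The identity
$$p(\zeta)\,\hat{\mathcal J}_{ab}(\zeta)=\hat\sigma_u^a(\zeta)\,\hat\sigma_v^b(-\zeta)$$
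extends from real $\zeta$ to this tube. At $\zeta=\kappa\theta$ it gives $\hat\sigma^a_u(\kappa\theta)\,\hat\sigma_v^b(-\kappa\theta)=0$ for all $a,b$ and all $\theta\in S^2$. By Lemma 7, for some $a,b$ both factors are nonzero real-analytic functions on the connected sphere. This is a contradiction.

*Step 3: the massless case.* Here $-\Delta\mathcal J_{aa}(y)=\int\sigma^a(x)\sigma^a(x-y)\,dx$. Let $\zeta\in\mathbb C^3$ with $\zeta^2=0$, so that all powers of $\zeta\cdot y$ are harmonic. Test this equation against $(\zeta\cdot y)^{2N}$, cut off at radius $R$. By (24), the left side is $O(R^{-1}\log R)$. Letting $R\to\infty$ gives
$$0=\iint\sigma^a(x)\sigma^a(x')\big(\zeta\cdot(x-x')\big)^{2N}dx\,dx'=(-1)^N\binom{2N}N\Big(\int\sigma^a(x)(\zeta\cdot x)^Ndx\Big)^2 .$$
The integrals converge by (21). Every other term of the binomial expansion contains a harmonic moment of degree less than $N$, and so vanishes. The polynomials $(\zeta\cdot x)^N$ span the homogeneous harmonic polynomials of degree $N$. This contradicts Lemma 8. ∎

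## 8. Proofs of Theorems A and B

If $u$ is tame and $\chi$ is a cutoff equal to $1$ near the origin, the maps $\Pi\big(\mathbf e+\chi(x/R)(u-\mathbf e)\big)$ are constant outside a ball. Their energies tend to $E(u)$ as $R\to\infty$. When $m=0$, this uses the boundedness of the gradient near infinity and $\int|\nabla\chi(\cdot/R)|^2R^{-2}|u-\mathbf e|^2\to0$, which follows from $u-\mathbf e\in L^6$. Placing such truncations far apart and using Lemma 1, we obtain
$$I_{Q(u^1)+\dots+Q(u^J)}\le E(u^1)+\dots+E(u^J)\qquad\text{for tame }u^1,\dots,u^J. \tag{25}$$

Next, for every $k\ne0$ there are minimizers $u^1,\dots,u^J$ with
$$\sum_iQ(u^i)=k,\qquad\sum_iE(u^i)\le I_k. \tag{26}$$
We prove this by induction on $\lfloor I_k/c_0\rfloor$. Apply Lemma 1 to a minimizing sequence and discard the profiles of charge zero. If one profile remains, it is a minimizer. Otherwise each remaining charge $k_i$ satisfies $I_{k_i}\le I_k-c_0$, and the induction hypothesis applies to it.

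**Proof of Theorem A.** Suppose $J\ge2$ in (26). Replace $u^1,u^2$ by the map given by Proposition 9. Then (25) gives $I_k<I_k$, which is absurd. So $J=1$, and $I_k$ is attained. The constant map attains $I_0=0$. Proposition 9, applied to minimizers of charges $k$ and $l$, gives $I_{k+l}<I_k+I_l$. ∎

**Proof of Theorem B.** Take two copies of the family (26), and apply Proposition 9 to the two copies of $u^1$. Then (25) gives $I_{2k}<2I_k$.

The charges in (26) are pairwise distinct. Otherwise we could take two of the minimizers to be equal, and Proposition 9 with (25) would give $I_k<I_k$. So every nonzero integer is a sum of distinct attained charges. Hence infinitely many charges are attained.

Finally, let $d=3$. Inverse stereographic projection has degree $\pm1$ and energy $12\pi^2+6\pi^2=18\pi^2$. For $|k|\ge2$ we have $I_k\ge24\pi^2$. Hence $c_0=I_1=I_{-1}$. Since $I_2<2I_1=2c_0$, the family (26) for $k=2$ has a single member, which attains $I_2$. A spatial reflection gives $k=-2$. ∎

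**Remark.** The last argument also applies to the massless Faddeev model, given the sharp curl–Sobolev inequality in the preprint [WZ]. That inequality reads $\int|\mathbf B|^{3/2}\ge16\pi^2|Q|^{3/4}$. Since $F\ge2|\mathbf B|+|\mathbf B|^2$, it gives $I_k\ge32\sqrt2\,\pi^2|k|^{3/4}$. The standard Hopf map gives $I_1\le64\pi^2$. So again $c_0=I_1$, and $I_{\pm2}$ is attained.
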